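\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\epsilon}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\E}{\mathbb{E}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{On Approaching Ratio $1/2$ for Maximum Directed Cut in a Stream}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The value of the maximum directed cut of an $n$-vertex graph can be approximated within a factor $1/2-\eps$ in one pass and $n^{1-\Omega_\eps(1)}$ space, while a factor $1/2+\eps$ requires $\Omega(n)$ space. We show that the space exponent must tend to $1$ as the ratio approaches $1/2$ from below: every one-pass $(1/2-\eps)$-approximation needs $\Omega(n^{1-g(\eps)})$ space, where $g(\eps)\to0$ as $\eps\to0$. This holds for insertion-only streams, for graphs whose components have bounded size, and for quantum algorithms.

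The best previous lower bound for a ratio below $1/2$ was $\Omega(\sqrt n)$ bits, and it was open whether polylogarithmically many qubits suffice. Our result establishes the infinite space hierarchy for this problem proposed by Singer. The same reduction shows that, for every constraint satisfaction problem, a quantum algorithm which beats the basic linear program needs $n^{1-o(1)}$ qubits.
\end{abstract}

\section{Introduction}
In the Max-DICUT problem we are given a directed graph $G$ on $n$ vertices. Its value $\val(G)$ is the largest number of arcs leaving a set of vertices. In the streaming version the arcs are inserted one by one in adversarial order, and the algorithm reads them once. An $\alpha$-approximation must output a number in $[\alpha\val(G),\val(G)]$ with probability at least $2/3$. The problem has been the main test case for streaming approximation of constraint satisfaction problems (CSPs), and most general algorithms in the area were first found for it.

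Guruswami, Velingker and Velusamy \cite{GVV17} obtained ratio $2/5-\eps$ in $O(\log n)$ bits. Chou, Golovnev and Velusamy \cite{CGV20} improved this to $4/9-\eps$ and showed that $4/9+\eps$ requires $\Omega(\sqrt n)$ bits. Saxena, Singer, Sudan and Velusamy showed that $\tilde O(\sqrt n)$ bits give a better ratio, now known to be at least $0.485$ \cite{SSSV23,HSV24}. They later reached $1/2-\eps$ in $n^{1-\Omega_\eps(1)}$ bits on bounded-degree graphs \cite{SSSV25}, and Azarmehr, Behnezhad, Ferrante and Saneian \cite{ABFS26} removed the degree bound. Ratio $1/2+\eps$ requires $\Omega(n)$ bits, by the theorem of Kapralov and Krachun \cite{KK19}. The threshold $1/2$ is the integrality gap $\alpha_{\rm LP}$ of the basic linear program, and the last two results have recently been extended to all CSPs \cite{ABF26,FMW26,STV26}.

Much less is known below this threshold, as Fei, Minzer and Wang point out \cite{FMW26}. The known $(1/2-\eps)$-approximations use nearly linear space when $\eps$ is small, but the lower bounds above would allow $\tilde O(\sqrt n)$ bits for every $\eps$. Singer \cite[Conjecture 9]{Sin25} conjectured that, for some $\eps,\delta>0$, \emph{sketching} algorithms need $\Omega(n^{1/2+\delta})$ bits. He went on to suggest a whole hierarchy, in which for every $\delta>0$ some ratio below $1/2$ requires $\Omega(n^{1-\delta})$ bits.

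The gap is wider for quantum algorithms. Kallaugher, Parekh and Voronova \cite{KPV24} achieve ratio $0.4844$ with polylogarithmically many qubits. The lower bound of Kallaugher and Parekh \cite{KP22} applies only above $1/2$, and the interval between the two has remained open (see the summary in \cite{WY26}).

\subsubsection*{Our Contributions}
We prove that the full hierarchy exists, for arbitrary streaming algorithms.

{\it No fixed space exponent below $1$ suffices to approach ratio $1/2$ for Max-DICUT, whether the memory is classical or quantum.}

\begin{theorem}[Lower Bound for Max-DICUT]\label{thm:main}
For every sufficiently small constant $\eps>0$, any one-pass classical or quantum $(1/2-\eps)$-approximation for Max-DICUT uses $\Omega_\eps(n^{1-g(\eps)})$ space, where
\[
g(\eps)=O\Big(\Big(\frac{\log\log(1/\eps)}{\log(1/\eps)}\Big)^{1/4}\Big).
\]
This holds for unweighted graphs without parallel arcs whose weak components have size $O_\eps(1)$.
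\end{theorem}

By \cite{ABFS26} the optimal space exponent is less than $1$ at every ratio below $1/2$. It therefore takes infinitely many different values. Our reduction is not specific to directed cuts, and it also gives the following.

\begin{theorem}[Quantum Lower Bound for CSPs]\label{thm:csp}
For every finite family of predicates over a finite alphabet, every $\alpha>\alpha_{\rm LP}$ and every $\delta>0$, any one-pass quantum $\alpha$-approximation uses $\Omega(n^{1-\delta})$ qubits.
\end{theorem}

With the algorithm of \cite{ABF26}, this shows that the supremum of the ratios attainable in $n^{1-\Omega(1)}$ space is the same for quantum and classical algorithms. Quantum lower bounds were known for particular CSPs, such as Max-Cut \cite{KP22} and Unique Games on hypergraphs \cite{AD24}. Table~\ref{tab} compares our bounds with earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
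\hline
Problem and ratio & Previous lower bound & Our lower bound & Upper bound\\
\hline
Max-DICUT, $1/2-\eps$, classical & $\sqrt n$ \cite{CGV20} & $n^{1-g(\eps)}$ & $n^{1-\Omega_\eps(1)}$ \cite{ABFS26}\\
Max-DICUT, $1/2-\eps$, quantum & no polynomial bound & $n^{1-g(\eps)}$ & $n^{1-\Omega_\eps(1)}$ \cite{ABFS26}\\
Any CSP, $\alpha_{\rm LP}+\eps$, quantum & special cases \cite{KP22,AD24} & $n^{1-o(1)}$ & $\tilde O(n)$ (sampling)\\
\hline
\end{tabular}
\caption{One-pass space bounds for small constant $\eps$.}\label{tab}
\end{table}

We do not determine the rate at which the exponent tends to $1$. The saving in the exponent in \cite{ABFS26} is doubly exponentially small in a power of $1/\eps$, which is far below our $g(\eps)$.

\subsubsection*{Technical Overview}
\noindent\textbf{Even versus odd.} We build on the method that Li and Woodruff \cite{LW16} used for Schatten norms. Their input is a direct sum of constant-size blocks. The Boolean Hidden Hypermatching problem of Verbin and Yu \cite{VY11} prevents the algorithm from telling whether each block has an even or an odd number of its $t$ optional entries. An additive function is then hard as soon as one of its $t$-th finite differences is non-zero. Related parity gadgets appear for Max-Cut in \cite{KKS15} and for subgraph counting in \cite{KKP18}.

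For an optimization problem, one such gadget typically changes the value by a factor close to $1$. We obtain a large gap by exchanging even gadgets for odd ones many times in succession. Give each edge an arrival time, and call a connected pattern \emph{narrow} if it has fewer than $t$ components at every moment. By inclusion--exclusion, two graphs with the same counts of narrow patterns differ by a sum of exchanges. A small reserve of spare gadgets lets us perform these exchanges one at a time.

\smallskip\noindent\textbf{A simple example.} A union of many random perfect matchings has maximum cut close to half of its edges. Its bipartite double cover has a cut containing every edge, and the two graphs look alike locally. (Covers have long been used in this way against distributed algorithms \cite{Ang80}.) So the reduction gives an $n^{1-o(1)}$ bound for beating $1/2$ on Max-Cut, which is a weak form of \cite{KK19}.

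\smallskip\noindent\textbf{Going below $1/2$.} For Max-DICUT we start the stream with a small amount $\beta$ of one-way arcs, which make the vertices biased, in the spirit of \cite{CGV20}. All later edges are bidirected. If a certain quadratic form is positive definite, the biases raise the optimum above that of a random cut by only $O(\beta^2)$. In one exceptional bipartite graph they raise it above the value guaranteed in a double cover by $\Omega(\beta)$. We construct a family with a parameter $\lambda$ which is positive definite for small $\lambda$. Its narrow pattern counts are polynomials in $\lambda$, and at $\lambda=1$ they equal those of a mixture containing the exceptional graph. A finite difference in $\lambda$ then yields the two hard distributions.

Ratios below $1/2$ were known to limit algorithms that round each vertex according to its bias alone \cite{FJ15,HSV24}. The difficulty with general streaming algorithms is that narrow patterns can be very large, because an algorithm can follow any path whose edges arrive in order. The degree of our polynomials must be independent of the degree of the graph. We achieve this by grouping the edges into a few phases, and by imitating large blocks of vertices with a signed mixture of small ones. The latter step uses the Stirling number identity from \cite{LW16}, and resembles the moment matching of \cite{RRSS09}.

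\section{Preliminaries}
\paragraph{Instances} Fix a finite alphabet and a finite family of predicates of arity at most $\kappa$. A \emph{constraint} applies a predicate to a tuple of distinct vertices. We do not distinguish orderings of the tuple that give the same function. An \emph{instance} $G$ is a finite collection of constraints, and $\val(G)$ is the largest number of them that one assignment satisfies. Isolated vertices are ignored. We write $G+G'$ for disjoint union and $mG$ for $m$ disjoint copies. The value is additive under disjoint union.

\begin{definition}
In a \emph{$J$-timed instance} every constraint has a time in $[J]=\{1,\dots,J\}$, and constraints with equal times share no vertex. The \emph{width} of a timed instance $H$ is the maximum over $j$ of the number of connected components formed by the constraints of time at most $j$.
\end{definition}

Isomorphisms preserve constraints and times. Let $\#(H,G)$ be the number of sub-instances (subsets of constraints) of $G$ isomorphic to $H$.

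For fixed $J$ and $t$ there are finitely many $H$ of width less than $t$, up to isomorphism. Indeed, suppose the constraints of time at most $j$ cover $n_j$ vertices. At most $n_{j-1}$ constraints of time $j$ meet an earlier one, and fewer than $t$ do not. Hence $n_j\le\kappa(n_{j-1}+t)$.

\paragraph{Communication Complexity}
\begin{definition}
In the Boolean Hidden Hypermatching problem $\mathrm{BHH}_{t,m}$, Alice holds $x\in\{0,1\}^{2tm}$. Bob holds $m$ disjoint $t$-tuples of coordinates, and a bit $w$ for each tuple $(u_1,\dots,u_t)$. The quantity $w\oplus x_{u_1}\oplus\dots\oplus x_{u_t}$ is promised to be the same for all tuples. Bob must output it with probability at least $2/3$ after one message from Alice. Shared randomness is allowed.
\end{definition}

\begin{theorem}[\cite{VY11}; quantum case \cite{SWY12,AD24}]\label{thm:bhh}
For fixed $t\ge2$ and even $m$, the problem $\mathrm{BHH}_{t,m}$ requires $\Omega(m^{1-1/t})$ bits, and $\Omega(m^{1-2/t})$ qubits.
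\end{theorem}

In \cite{VY11} the tuples cover all coordinates, and adding unused coordinates cannot make the problem easier. In \cite{AD24} the task is to distinguish the true parities from uniform bits with constant bias. A protocol for our version does this when run either on Bob's bits or on their complements.

\section{Maximum Directed Cut}
We begin with a general criterion for hardness. It takes the place of the single finite difference in \cite[Theorem 4]{LW16}. All random instances below have finitely many outcomes, with rational probabilities.

\begin{theorem}\label{thm:reduction}
Fix $t\ge2$, $J$ and $\nu_1>\nu_0>0$. Suppose that for infinitely many $N$ there are random $J$-timed instances $Y_N$ and $Z_N$ such that
\begin{enumerate}
\item[(i)] $\E\#(H,Y_N)-\E\#(H,Z_N)=o(N)$ for every connected $H$ of width less than $t$;
\item[(ii)] $\E\val(Y_N)\ge\nu_1N-o(N)$ and $\E\val(Z_N)\le\nu_0N+o(N)$.
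\end{enumerate}
Then for each $\alpha\in(\nu_0/\nu_1,1]$, a one-pass $\alpha$-approximation needs $\Omega(n^{1-1/t})$ bits, or $\Omega(n^{1-2/t})$ qubits if it is quantum. The hard inputs are disjoint unions of sub-instances of outcomes of $Y_N$ and $Z_N$, for one fixed $N$.
\end{theorem}

Fix an algorithm using space $S$ on $n$ vertices, and a threshold $\theta$. Given a timed instance $G$, name its vertices by a uniformly random injection into $[n]$. Stream the constraints in order of time, breaking ties lexicographically. Let $\acc(G)$ be the probability that the output exceeds $\theta$. It depends only on the isomorphism class of $G$.

For a connected $H$, let $H^+$ be the disjoint union of all $F\subseteq H$ with $|H\setminus F|$ even. Let $H^-$ be the disjoint union of those with $|H\setminus F|$ odd.

\begin{lemma}\label{lem:swap}
Let $H$ be connected and of width at least $t$. There are a constant $c_H$ and a disjoint union $W_H$ of sub-instances of $H$ with the following property. If $C$ is a timed instance, $n\ge|V(C)|+c_Hm$, and
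\[
\big|\acc(C+mW_H+mH^+)-\acc(C+mW_H+mH^-)\big|\ge\delta,
\]
then $\mathrm{BHH}_{t,m}$ has a protocol of cost $O(S/\delta^2)$.
\end{lemma}
\begin{proof}
Choose $j$ so that the constraints of time at most $j$ form at least $t$ components. Let $C_1,\dots,C_t$ be $t$ of these components, and pick $e_i\in C_i$. For $F\subseteq H\setminus\{e_1,\dots,e_t\}$ and $z\in\{0,1\}^t$ put $F_z=F\cup\{e_i:z_i=1\}$. Let $I$ be the set of pairs $(F,z)$ with $|H\setminus F_z|$ even. For every $y\in\{0,1\}^t$,
\begin{equation}\label{eq:shift}
\sum_{(F,z)\in I}F_{z\oplus y}\cong\begin{cases}H^+,&y\text{ has even weight},\\ H^-,&y\text{ has odd weight}.\end{cases}
\end{equation}

For each coordinate $u$, each $i\in[t]$ and each $b\in\{0,1\}$, Alice builds a \emph{kit} $(u,i,b)$. It has a fresh copy of $V(C_i)$ for each $(F,z)\in I$. On that copy she places $F\cap C_i$, and she adds $e_i$ if $z_i\oplus x_u\oplus b=1$. For fixed $F$ the vector $z$ ranges over a parity class. As $t\ge2$, the bit $z_i$ takes both values equally often. So the isomorphism class $B_i$ of the kit depends only on $i$.

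For a tuple $(u_1,\dots,u_t)$ with bit $w$, Bob selects the kits $(u_1,1,w),(u_2,2,0),\dots,(u_t,t,0)$. For each $(F,z)\in I$, the $t$ corresponding pieces are completed to a copy of $F_{z\oplus y}$, where $y=(x_{u_1}\oplus w,x_{u_2},\dots,x_{u_t})$. The completion adds the constraints of $F$ outside $C_1\cup\dots\cup C_t$. For the remaining vertices of $H$ it uses fresh vertices, indexed by $(F,z)$ and by the position of the tuple in Bob's list. Added constraints of time at most $j$ involve only these fresh vertices, so Alice can insert them. The other added constraints do not depend on $x$, so Bob can insert them.

Of the $4tm$ kits of class $B_i$, exactly $m$ are selected. Put $W_H=(4t-1)(B_1+\dots+B_t)$. The players also include a copy of $C$. By \eqref{eq:shift}, the whole instance is isomorphic to $C+mW_H+mH^+$ if the answer is $0$, and to $C+mW_H+mH^-$ if it is $1$. It uses $|V(C)|+O_H(m)$ vertices, indexed independently of the inputs.

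The players name these vertices by a shared random injection. Alice streams all constraints of time at most $j$ and sends the memory state. Bob streams the rest. With $O(1/\delta^2)$ independent repetitions he can tell the two acceptance probabilities apart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Regard an instance as the sum of its components, in the free abelian group generated by the isomorphism classes of connected timed instances. Instances that are equal in this group are isomorphic. M\"obius inversion gives $G=\sum_{H\subseteq G}\sum_{F\subseteq H}(-1)^{|H\setminus F|}F$. If $H=H_1+H_2$ with both parts non-empty, then $F=(F\cap H_1)+(F\cap H_2)$, and the alternating sum of each summand is zero. Therefore
\begin{equation}\label{eq:mobius}
G=\sum_{H\text{ connected}}\#(H,G)\,(H^+-H^-).
\end{equation}

Let $\Delta$ be a common denominator of the probabilities in $Y_N$ and $Z_N$. Then $Y=\Delta\E Y_N$ and $Z=\Delta\E Z_N$ are instances. By \eqref{eq:mobius}, $Y-Z=\sum_H d_H(H^+-H^-)$ with integers $d_H$. By (i), $d_H=o(\Delta N)$ for each of the finitely many $H$ of width less than $t$. Cancel each such term by adding $|d_H|$ copies of one of $H^\pm$ to $Y$, and $|d_H|$ copies of the other to $Z$. This adds $o(\Delta N)$ constraints. By (ii), we can fix $N$ so large that the resulting instances satisfy
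\[
\val(Z')<\alpha\val(Y'),\qquad Y'-Z'=\sum_{i=1}^h(U_i-V_i).
\]
Here $\{U_i,V_i\}=\{H_i^+,H_i^-\}$ for connected instances $H_i$ of width at least $t$, with repetitions allowed.

Let $X=\sum_i(V_i+W_{H_i})$, and choose an integer $c$ with $\val(cZ'+X)<\alpha\val(cY'+X)$. Start from $cZ'+X$. For $i=1,\dots,h$ in turn, replace the summand $V_i$ of $X$ by $U_i$. The result is isomorphic to $(c-1)Z'+Y'+X$, so it again contains a copy of $X$. After $c$ such rounds we reach $cY'+X$. None of these $ch+1$ instances depends on $n$.

Take $m$ disjoint copies of each of them, where $m=\Theta(n)$ is even and small enough for Lemma~\ref{lem:swap} to apply at every step. Set $\theta=m\val(cZ'+X)$. The first instance has acceptance probability at most $1/3$ and the last at least $2/3$. Some step therefore changes it by at least $1/(3ch)$. Lemma~\ref{lem:swap} and Theorem~\ref{thm:bhh} finish the proof.
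\end{proof}

Our main result, in its precise form, is the following.

\begin{theorem}\label{thm:dicut}
For every integer $t\ge2$ there is $\eps_t\ge2^{-O(t^4\log t)}$ such that a one-pass $(1/2-\eps_t)$-approximation for Max-DICUT needs $\Omega_t(n^{1-1/t})$ bits, or $\Omega_t(n^{1-2/t})$ qubits if it is quantum. This holds for graphs without parallel arcs whose weak components have size $O_t(1)$.
\end{theorem}

Theorem~\ref{thm:main} follows by taking $t$ to be a small constant multiple of $(\log(1/\eps)/\log\log(1/\eps))^{1/4}$, rounded down, and $g(\eps)=2/t$. The next section constructs the instances to which we apply Theorem~\ref{thm:reduction}.

\section{Proof of Theorem~\ref{thm:dicut}}
We use two kinds of constraints. An \emph{arc} is satisfied if it leaves the chosen set. A \emph{link} is satisfied if its endpoints are separated. A link is streamed as two opposite arcs, which preserves the value. Both kinds are called edges. Put
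\[
r=8t,\qquad K=r^2,\qquad p=\frac t{2K},\qquad d=2Kr,\qquad\lambda_0=K^{-r}.
\]
We shall later choose $\beta\in(0,1/2]$ and an integer $D$ such that $\beta D$ is an integer. There are $J=(\beta+K)D$ times. The first $\beta D$ form \emph{phase} $0$. They are followed by phases $1,\dots,K$, of $D$ times each.

\paragraph{Templates} A \emph{template} $\T$ consists of a finite set $A$ of \emph{labels} and, for each $k\in[K]$, a partition of $A$ into \emph{$k$-blocks}. Every block $B$ has a sign $\sgn(B)=\pm1$. For $v\in\mathbb R^A$ let
\[
\|v\|^2=\frac1{|A|}\sum_av_a^2,\qquad
Q(v)=\frac1{|A|}\sum_{k=1}^K\ \sum_{k\text{-blocks }B}\frac{\sgn(B)}{|B|}\Big(\sum_{a\in B}v_a\Big)^2.
\]
The \emph{defect} of $\T$ is $\eta(\T)=\max_{v\in[-1,1]^A}(\|v\|^2-Q(v))$. Let $\T^+$ and $\T^-$ be the templates with one label in which all blocks are positive and all blocks are negative, respectively.

For $N$ divisible by $2|A|$ we define a random timed graph $G_N(\T)$. Its $2N$ vertices are divided equally into classes $(a,\tau)\in A\times\{+,-\}$. At each time we independently add a perfect matching, chosen uniformly subject to the following rules.
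\begin{itemize}
\item In phase $0$ it consists of arcs from class $(a,+)$ to class $(a,-)$, for every $a$.
\item In phase $k\ge1$ it consists of links. For a negative $k$-block $B$, it matches $B\times\{+\}$ with $B\times\{-\}$. For a positive $k$-block, it matches each of these two sets within itself.
\end{itemize}
Finally, if a pair of vertices has received several edges, we delete all of them. The expected number of deletions is $O(1)$ as $N\to\infty$.

Let $\tilde G_N(\T)$ be the bipartite double cover of $G_{N/2}(\T)$. Thus each vertex $x$ has copies $x^0,x^1$, and each edge $(x,y)$ is replaced by $(x^0,y^1)$ and $(x^1,y^0)$. The set of all $x^0$ satisfies every link and half of the arcs. In $G_N(\T^-)$, the set of vertices with $\tau=+$ satisfies every edge. Hence
\begin{equation}\label{eq:yes}
\E\val(\tilde G_N(\T))\ge ND(K+\beta/2)-O(1),\qquad \E\val(G_N(\T^-))\ge ND(K+\beta)-O(1).
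\end{equation}

Let $H$ be a timed tree whose edges are arcs in phase $0$ and links afterwards. Choose a root, give it a uniformly random class $(a,\tau)$, and propagate classes outwards. An arc keeps the label and negates $\tau$. A link of phase $k$ moves to a uniformly random label in the $k$-block $B$ of the current label, and multiplies $\tau$ by $\sgn(B)$. Define
\[
\pi_H(\T)=\Pr\{\text{the tail of every arc of $H$ has }\tau=+\}.
\]
For all other connected $H$ put $\pi_H(\T)=0$.

We need three lemmas. The first two are proved in Section~\ref{sec:basic}. The first also shows that $\pi_H$ does not depend on the root.

\begin{lemma}\label{lem:count}
Fix $\T$ and a connected $H$. Both $\E\#(H,G_N(\T))$ and $\E\#(H,\tilde G_N(\T))$ are equal to $2N\pi_H(\T)/|\Aut H|+o(N)$.
\end{lemma}

\begin{lemma}\label{lem:value}
$\E\val(G_N(\T))\le ND\big(K/2+\beta/4+\beta^2/4+2\eta(\T)\big)+4\sqrt J\,N+o(N)$.
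\end{lemma}

The third lemma is the core of the argument, and is proved in Section~\ref{sec:family}. Note that $d$, $\lambda_0$ and $p$ do not depend on $\beta$ or $D$.

\begin{lemma}\label{lem:family}
For each rational $\lambda\in[0,\lambda_0]$ and all sufficiently divisible $L$ there is a random template $\T_{\lambda,L}$, and for each connected $H$ of width less than $t$ there is a polynomial $P_H$ of degree at most $d$, such that
\begin{enumerate}
\item[(a)] $\E\eta(\T_{\lambda,L})\to0$ as $L\to\infty$;
\item[(b)] $\E\pi_H(\T_{\lambda,L})\to P_H(\lambda)$ as $L\to\infty$;
\item[(c)] $P_H(1)=p\,\pi_H(\T^-)+(1-p)\,\pi_H(\T^+)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dicut}]
For $0\le i\le d$ let $\xi_i=i\lambda_0/d$ and $c_i=\prod_{j\ne i}(1-\xi_j)/|\xi_i-\xi_j|>0$. Since $d$ is even, Lagrange interpolation gives
\begin{equation}\label{eq:evenodd}
\sum_{i\text{ even}}c_iP(\xi_i)=P(1)+\sum_{i\text{ odd}}c_iP(\xi_i)
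\end{equation}
for every polynomial $P$ of degree at most $d$. Let $\Gamma$ be the common value of the two sides for $P\equiv1$. Then
\[
1\le\Gamma\le\sum_{i=0}^d\frac{(d/\lambda_0)^d}{i!\,(d-i)!}\le(2e/\lambda_0)^d=2^{O(t^4\log t)}.
\]
Let $Z_N$ be $G_N(\T_{\xi_i,L})$ with probability $c_i/\Gamma$, for each even $i$. Let
\[
Y_N=\begin{cases}
\tilde G_N(\T_{\xi_i,L})&\text{with probability }c_i/\Gamma,\text{ for each odd }i,\\
\tilde G_N(\T^+)&\text{with probability }(1-p)/\Gamma,\\
G_N(\T^-)&\text{with probability }p/\Gamma.
\end{cases}
\]
Set $\beta=p/(2\Gamma)$. Choose $D$ so that $\beta D$ is an integer and $4\sqrt{(K+1)/D}\le\beta^2/8$. This fixes $J$, so only finitely many $H$ have width less than $t$. Now let $L\to\infty$, and for each $L$ take $N$ sufficiently large and divisible.

Condition (i) of Theorem~\ref{thm:reduction} follows from Lemma~\ref{lem:count}, Lemma~\ref{lem:family}(b,c), and \eqref{eq:evenodd} with $P=P_H$. By \eqref{eq:yes}, Lemma~\ref{lem:value} and Lemma~\ref{lem:family}(a), condition (ii) holds with
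\[
\nu_1=D\Big(K+\frac\beta2+\frac p\Gamma\cdot\frac\beta2\Big)=D\Big(K+\frac\beta2+\beta^2\Big),\qquad
\nu_0=D\Big(\frac K2+\frac\beta4+\frac{3\beta^2}8\Big).
\]
Thus $\nu_0/\nu_1\le1/2-\beta^2/(8(K+1))$, and we may take $\eps_t=\beta^2/(10(K+1))$. No outcome of $Y_N$ or $Z_N$ has two edges on the same pair of vertices, so the hard inputs have no parallel arcs.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:count} and~\ref{lem:value}}\label{sec:basic}
\begin{proof}[Proof of Lemma~\ref{lem:count}]
A vertex meets at most one edge of each time, so an embedding of $H$ is determined by the image of the root. Start at a uniformly random vertex of $G_N(\T)$, before the deletions, and reveal its neighborhood to depth $|V(H)|$ one edge at a time. Only $O(1)$ edges are revealed. Each new endpoint is uniform in the set prescribed by the rules, apart from $O(1)$ excluded vertices.

With probability $1-O(1/N)$ the neighborhood is therefore a tree, and none of its edges is deleted. If $H$ is a tree, the classes met by following its times are distributed as in the definition of $\pi_H$, up to $O(1/N)$ in total variation. We obtain an embedding exactly when the kinds of edges and the directions of arcs agree. So the expected number of embeddings is $2N\pi_H(\T)+O(1)$.

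If the neighborhood of a vertex is a tree, both of its copies in the double cover have the same neighborhood. This gives the claim for $\tilde G_N(\T)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:value}]
Deletions cannot increase the value, so we ignore them. Fix a set of vertices, and write the fraction of class $(a,\tau)$ that it contains as $1/2+u_a+\tau v_a$. Then $|v_a|\le1/2$. An arc with label $a$ is satisfied with probability
\[
(1/2+u_a+v_a)(1/2-u_a+v_a)\le1/4+v_a+v_a^2.
\]
Let $u_B$ and $v_B$ be the averages of $u$ and $v$ over a block $B$. The expected fraction of satisfied links in $B$ is $1/2-2u_B^2-2\sgn(B)v_B^2+O(1/N)$. The block holds a fraction $|B|/|A|$ of the $N$ links at each time of its phase. Up to $O(1/N)$, the expected number of satisfied edges divided by $ND$ is therefore at most
\[
\frac K2+\frac\beta4+\frac\beta{|A|}\sum_a(v_a+v_a^2)-2Q(v)
\le\frac K2+\frac\beta4+\frac1{|A|}\sum_a(\beta v_a-v_a^2)+2\eta(\T).
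\]
Each term $\beta v_a-v_a^2$ is at most $\beta^2/4$.

Expose the $JN$ edges in turn, always revealing the partner of the first unmatched vertex of the current matching. The completions of two possible outcomes can be coupled by a switch of two edges. So the Doob martingale of the number of satisfied edges has differences at most $2$. By Azuma's inequality, this number exceeds its mean by $4\sqrt J\,N$ with probability at most $e^{-2N}$. A union bound over the $4^N$ vertex sets completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:family}}\label{sec:family}
Each label will have a \emph{type} $R\subseteq[K]$ with $|R|\le t$, which lists the phases in which its block is negative. Positive blocks will have size at most $r$. We first define signed measures on types and on sizes.

\paragraph{Types} The measures $\rho_0$ and $\rho_1$ give equal weight to types of equal size. For $0\le j\le t$, the total weight of the types of size $j$ is $1/(t+1)$ under $\rho_0$. Under $\rho_1$ it is
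\[
(1-p)\mathbf 1_{\{j=0\}}+p\prod_{0\le j'\le t,\ j'\ne j}\frac{K-j'}{j-j'}.
\]
A fixed set $I$ of size $i\le t$ is contained in a fraction $\binom ji/\binom Ki$ of the types of size $j$. This is a polynomial in $j$ of degree at most $t$, with value $1$ at $j=K$. By Lagrange interpolation, $\rho_1$ has total mass $1$, and $\rho_1\{R\supseteq I\}=p$ whenever $1\le|I|\le t$. Let $\rho^*$ be the distribution that picks $[K]$ with probability $p$ and $\emptyset$ otherwise. Inclusion--exclusion shows that
\begin{equation}\label{eq:types}
\text{for }|I|\le t,\text{ the law of }R\cap I\text{ is the same under }\rho_1\text{ and }\rho^*.
\end{equation}
Put $\rho_\lambda=(1-\lambda)\rho_0+\lambda\rho_1$. Since $\rho_0\{k\in R\}=t/(2K)=p$, we have $\rho_\lambda\{k\in R\}=p$ for all $\lambda$ and $k$.

\paragraph{Sizes} Let $\gamma=1/(4K^2)$. Put $q_0(s)=\gamma$ for $2\le s\le r$, and $q_0(1)=1-(r-1)\gamma$. For $s\in[r]$ put
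\[
q_1(s)=(-1)^{r-s}\binom rs\frac{s^r}{r!},\qquad q_\lambda=(1-\lambda)q_0+\lambda q_1.
\]
The finite difference $\sum_{s=0}^r(-1)^{r-s}\binom rs s^i$ is $r!$ for $i=r$ and $0$ for $i<r$. Hence
\begin{equation}\label{eq:sizes}
\sum_{s=1}^rq_1(s)\,\psi(1/s)=\psi(0)\quad\text{for every polynomial $\psi$ of degree less than $r$}.
\end{equation}
In particular $q_\lambda$ has total mass $1$.

We have $|q_1(s)|\le6^r$, and $\rho_1$ gives weight at least $-K^t$ to each size. Also $\lambda_06^r\le\gamma/2$ and $\lambda_0K^t\le1/(2t+2)$. So for $0\le\lambda\le\lambda_0$ both $\rho_\lambda$ and $q_\lambda$ are probability distributions, and $q_\lambda(s)\le2\gamma$ for $s\ge2$.

\paragraph{The template} The template $\T_{\lambda,L}$ has $L$ labels, of which exactly $\rho_\lambda(R)L$ have type $R$. For each $k$, the labels whose type contains $k$ form one negative $k$-block. The other labels are split into positive $k$-blocks so that a fraction $q_\lambda(s)$ of them lie in blocks of size $s$. The splitting is uniformly random, and independent for different $k$.

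Suppose we start from a uniformly random label and make a bounded number of steps, each of which reveals a positive block of a known label or samples from a negative block. Only boundedly many labels are seen, so an accidental repetition has probability $O(1/L)$. Up to $O(1/L)$ in total variation, the exploration follows this \emph{limit process}.
\begin{itemize}
\item The first label has a type drawn from $\rho_\lambda$.
\item A sample from a negative $k$-block is a new label, with type drawn from $\rho_\lambda(\cdot\mid k\in R)$.
\item When a positive $k$-block is first reached, its size $s$ is drawn from $q_\lambda$. Its other $s-1$ members are new labels, with independent types drawn from $\rho_\lambda(\cdot\mid k\notin R)$.
\end{itemize}

\begin{proof}[Proof of (a)]
By Cauchy--Schwarz, a negative block $B$ contributes at least $-\sum_{a\in B}v_a^2$ to $L\cdot Q(v)$. Together the negative blocks contribute at least $-t\sum_av_a^2$.

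Consider the incidence graph between labels and positive blocks. Root each component that is a tree at a label. A block $B$ of such a component has a parent label $a$, and its other members are its children. We have $v_a^2\le2(\sum_{b\in B}v_b)^2+2|B|\sum_{b\in B\setminus\{a\}}v_b^2$, and so
\[
\frac1{|B|}\Big(\sum_{b\in B}v_b\Big)^2\ge\frac{v_a^2}{2r}-\sum_{b\in B\setminus\{a\}}v_b^2.
\]
Every label is a child of at most one block, and the parent of at least $K-t-1$ blocks. Since $(K-t-1)/(2r)-1\ge t+1$, the blocks of the component contribute at least $(t+1)v_a^2$ for each of its labels $a$. Positive blocks in other components contribute a non-negative amount. So $\eta(\T_{\lambda,L})$ is at most $t+1$ times the fraction of labels whose component contains a cycle.

In the limit process, the component of the first label is a branching process. The expected number of children of a label is at most $K\sum_sq_\lambda(s)(s-1)\le K\gamma r^2=1/4$, so it is almost surely a finite tree. Truncating the exploration at a large fixed size shows that the component of a random label of $\T_{\lambda,L}$ is a tree with probability $1-o(1)$.
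\end{proof}

\begin{proof}[Proof of (b)]
We may assume that $H$ is a tree with arcs in phase $0$ and links afterwards, and that its arcs form at least two components. In all other cases $\pi_H$ does not depend on the template, and a constant $P_H$ satisfies (b) and (c).

Contract each component of arcs to one node, called a \emph{terminal}. All its vertices receive the same label. There are fewer than $t$ terminals. Let $U$ be the smallest subtree of the contracted tree that contains them, rooted at a terminal. The leaves of $U$ are terminals. Consequently
\begin{equation}\label{eq:branch}
\max_x\deg_U(x)<t,\qquad\sum_x\max\{\deg_U(x)-2,0\}<t.
\end{equation}

A \emph{$k$-segment} is a connected component of the edges of $U$ of phase $k$. A \emph{joint} is a node that is a terminal or lies in more than one segment. The top node of a segment is a joint. Given its label $a$, the other nodes of a $k$-segment receive independent uniform labels from the $k$-block of $a$. Call the sign of that block the sign of the segment. These signs and the value of $\tau$ at the root determine $\tau$ at all endpoints of arcs. Thus $\pi_H(\T)=\E\varphi(\sigma)$, where $\sigma$ lists the signs of the segments and the function $\varphi$ depends only on $H$. To generate $\sigma$ it suffices to draw labels for the joints.

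We claim that \emph{for each $k$, fewer than $r$ joints lie on $k$-segments}. Let $U_{\le k}$ be the forest formed by the edges of $U$ of phase at most $k$. The edges of $H$ of phase at most $k$ form fewer than $t$ components. After the contraction each is a subtree, and its intersection with $U$ is connected or empty. So $U_{\le k}$ has fewer than $t$ components. A tree with an edge has $2+\sum_x\max\{\deg(x)-2,0\}$ leaves, so by \eqref{eq:branch} the forest $U_{\le k}$ has fewer than $3t$ leaves.

Fewer than $2t$ nodes of $U$ are terminals or have degree at least $3$. Any other joint on a $k$-segment has one edge of phase $k$ and one of a phase $k'\ne k$. It is a leaf of $U_{\le k}$ if $k'>k$, and a leaf of $U_{\le k-1}$ if $k'<k$. The total is less than $2t+3t+3t=r$, which proves the claim. In particular there are at most $Kr$ joints and at most $Kr$ segments.

Now draw the labels of the joints from the root downwards, in the limit process. A \emph{history} records the type of the root and the outcome of each draw. An outcome is either a specified member of the block that has appeared before, or a member that has not, together with its type. Block sizes are not recorded. The histories consistent with the rules form a finite set independent of $\lambda$, and each determines $\sigma$.

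Consider a positive block $B$ of size $s$, of which $i$ members have appeared so far. The next draw from $B$ returns each of them with probability $1/s$, and a new member with probability $1-i/s$. By the claim, fewer than $r$ draws are made from $B$ in total. So the product of these factors along a history is $\psi_B(1/s)$, for a polynomial $\psi_B$ of degree less than $r$. This remains correct if the history shows more than $s$ members, because one factor is then zero. With $p_-=p$ and $p_+=1-p$, the probability of the history is
\begin{equation}\label{eq:history}
\rho_\lambda(R_{\rm root})\prod_{\text{new labels }a}\frac{\rho_\lambda(R_a)}{p_{\sgn(B_a)}}\ \prod_{\text{positive blocks $B$ used}}\ \sum_{s=1}^rq_\lambda(s)\,\psi_B(1/s),
\end{equation}
where $R_a$ is the type of $a$ and $B_a$ is the block from which it was drawn.

There are at most $2Kr=d$ factors in \eqref{eq:history}, each affine in $\lambda$. Define $P_H(\lambda)$ as the sum over histories of $\varphi(\sigma)$ times \eqref{eq:history}. This is a polynomial of degree at most $d$. For $\lambda\le\lambda_0$ it equals $\E\varphi(\sigma)$ in the limit process, which proves (b).
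\end{proof}

\begin{proof}[Proof of (c)]
Put $\lambda=1$ in \eqref{eq:history}. By \eqref{eq:sizes} the factor of a positive block becomes $\psi_B(0)$. This is $1$ if every draw from $B$ is new, and $0$ otherwise. So only histories in which all joints have distinct labels remain.

Group these histories by $\sigma$. Say that a type $R$ \emph{fits} $\sigma$ at a joint $x$ if, for every $k$-segment through $x$, we have $k\in R$ exactly when the segment is negative. For a joint $x$ other than the root, let $\sigma_x$ be the sign of the segment containing its parent edge. Summing over the type of each joint separately gives
\[
P_H(1)=\sum_\sigma\varphi(\sigma)\,\frac{\prod_{\text{joints }x}\rho_1\{R\text{ fits }\sigma\text{ at }x\}}{\prod_{\text{joints }x\ne\text{root}}p_{\sigma_x}}.
\]
By \eqref{eq:branch}, each event in the numerator involves fewer than $t$ phases. By \eqref{eq:types} we may replace $\rho_1$ by $\rho^*$. The numerator then vanishes unless any two segments that share a joint have the same sign. As $U$ is connected, only the all-negative and all-positive $\sigma$ remain. Their weights are $p$ and $1-p$, and the corresponding values of $\varphi$ are $\pi_H(\T^-)$ and $\pi_H(\T^+)$.
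\end{proof}

\section{General CSPs}
The basic linear program of an instance $\Phi$ chooses a distribution $\mu_x$ on the alphabet for each vertex $x$. For each constraint $C$ it chooses a distribution $\mu_C$ on assignments to the vertices of $C$, with marginals $\mu_x$. Its value $\lp(\Phi)$ is the maximum of $\sum_C\Pr_{\mu_C}\{C\text{ is satisfied}\}$, and $\alpha_{\rm LP}=\inf_\Phi\val(\Phi)/\lp(\Phi)$. As in the classical lower bounds \cite{FMW26,STV26}, we start from an integrality gap instance and compare a planted random copy of it with an unplanted one.

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Choose $\Phi$ with $\val(\Phi)<\alpha\lp(\Phi)$, and a rational optimal solution of its linear program. Replace each vertex $x$ by a cloud of $N$ vertices, where $N$ is sufficiently divisible. Give each constraint $C$ its own $D$ times. At each of them, independently add $N$ disjoint copies of $C$, each taking one vertex from the cloud of every vertex of $C$.

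In $Z_N$ these hypermatchings are uniformly random. For $Y_N$, first fix an assignment whose empirical distribution on the cloud of $x$ is $\mu_x$. Then choose each hypermatching uniformly among those whose tuples have empirical distribution $\mu_C$. Such hypermatchings exist because the marginals agree. The fixed assignment shows that $\val(Y_N)\ge ND\lp(\Phi)$.

Explore either instance to a fixed depth from a vertex in the cloud of $x$. Every step chooses vertices uniformly from sets of size $\Omega(N)$, so with probability $1-O(1/N)$ no vertex is reached twice. The neighborhood is then a timed hypertree determined by $x$ alone. Hence condition (i) of Theorem~\ref{thm:reduction} holds for every $t$.

An assignment to the clouds induces a product distribution on assignments to $\Phi$. It therefore satisfies at most $ND\val(\Phi)$ constraints of $Z_N$ in expectation. The martingale argument of Lemma~\ref{lem:value} applies, with differences at most $\kappa$ and a union bound over $2^{O_\Phi(N)}$ assignments. It gives $\E\val(Z_N)\le ND\val(\Phi)+O_\Phi(N\sqrt D)$. For large $D$, condition (ii) holds with $\nu_0/\nu_1<\alpha$. Apply Theorem~\ref{thm:reduction} with $t\ge2/\delta$.
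\end{proof}

\end{document}
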